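# Double points of immersions and a linear improvement of the Freudenthal theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** By Freudenthal's theorem, every element of the $n$-th stable homotopy group of a space $X$ is represented by a map $S^{n+k}\to\Sigma^kX$ once $k>n$. We show that $k\ge n-\min\{n/24,\,d/3\}+3$ suffices, where $d$ is the distance from $n$ to the nearest power of $2$. Away from powers of $2$ the saving is thus a fixed fraction of $n$. By Mahowald's examples, its dependence on $d$ cannot be better than linear. In the same range, every immersion of a closed $n$-manifold in $\mathbb R^{n+k}$ with trivial normal bundle is regularly homotopic to an embedding. The proof rests on a filtered form of the Segal conjecture for the group of order two.

---

Consider a closed smooth manifold $N^n$, $n\geq1$, and a self-transverse immersion $f\colon N\looparrowright\mathbb R^{n+k}$ with trivialized normal bundle. The pairs $(x,y)$ with $x\ne y$ and $f(x)=f(y)$ form a closed manifold $\Sigma_f$ of dimension $n-k$, on which the group $C_2$ of order two acts freely. Write $\lambda$ for the resulting line bundle over $\Sigma_f/C_2$. This quotient is immersed in $\mathbb R^{n+k}$ with normal bundle $k\oplus k\lambda$, and it maps to the Borel construction of $N\times N$. It therefore represents a class
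$$\mathcal H(f)\in\pi^s_{n+k}(D_2\Sigma^kN_+),\qquad\text{where } D_2Z=(Z\wedge Z)_{hC_2}.$$

The characteristic number $w_1(\lambda)^{n-k}[\Sigma_f/C_2]$ is the stable Hopf invariant of $f$. Adams [Ad] proved that it vanishes unless $n=1,3,7$. This underlies Akhmetiev's theorem [Ak] that maps between compact stably parallelizable $n$-manifolds, $n\neq1,2,3,7$, can be approximated by embeddings in $\mathbb R^{2n}$. Melikhov [Me] gave an account of that theorem and settled the case of spheres in dimensions $2$, $3$ and $7$. To go below $\mathbb R^{2n}$ one must deal with the whole class $\mathcal H(f)$, which involves the stable stems up to dimension $n-k$. We prove that it vanishes in a range of values of $n-k$ that grows linearly with $n$, provided $n$ stays away from powers of $2$.

For a connected pointed CW complex $Z$, let $\mathcal H\colon\pi_i^s(Z)\to\pi_i^s(D_2Z)$ be the second stable James–Hopf invariant. We use four classical facts.

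1. $\mathcal H$ commutes with suspension, via the map $\Sigma D_2Z\to D_2\Sigma Z$ induced by the diagonal of $S^1$ (Kuhn [Ku]).
2. If $Z$ is $(k-1)$-connected, $k\geq2$, then for $i\le3k-2$ there is an exact sequence (see Milgram [Mi])
$$\pi_i(Z)\to\pi^s_i(Z)\xrightarrow{\mathcal H}\pi_i^s(D_2Z)\to\pi_{i-1}(Z)\to\pi_{i-1}^s(Z).$$
3. $\mathcal H(f)$ is the value of $\mathcal H$ on the class in $\pi_{n+k}^s(\Sigma^kN_+)$ represented by $f$ (Koschorke–Sanderson [KS]).
4. If $2k\ge n+3$, then $f$ is regularly homotopic to an embedding iff $\mathcal H(f)=0$ (Hatcher–Quinn [HQ; §2]).

For $Z=\Sigma^kX$ and $i=n+k$ with $k>n$, the target of $\mathcal H$ is zero, and (2) gives the surjectivity part of Freudenthal's theorem. For spheres, Mahowald [M1] studied the sequence (2) by computation in a bounded range of $n-k$. I know of no published surjectivity theorem in which $n-k$ is allowed to grow with $n$.

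**Example 1.** An eversion of $S^{n-1}$, $n=3,7$, closes up to an immersion $S^n\looparrowright\mathbb R^{n+1}$ with nonzero stable Hopf invariant (see [Me]). In these dimensions Freudenthal's bound is exact.

**Example 2.** Mahowald's element $\eta_r\in\pi^s_{2^r}$, $r\geq4$, has Hopf invariant $\nu$ and is born on $S^{2^r-2}$ ([M2]; see also [Ra; §1.5]). Take $X=S^d$ and $n=2^r+d$. Then $\pi_{n+k}(\Sigma^kX)\to\pi_n^s(X)$ is not onto for $1\le k<n-2d-2$.

**Definition.** For $n\ge1$, let $d(n)$ be the distance from $n$ to the nearest power of $2$, and put
$$s(n)=\Bigl\lfloor\min\Bigl\{\frac n{24},\frac{d(n)}3\Bigr\}\Bigr\rfloor-2 .$$

**Theorem 1.** *Let $X$ be a pointed CW complex and let $k\ge n-s(n)$. Then $\mathcal H$ vanishes on $\pi^s_{n+k}(\Sigma^kX)$, and the stabilization map $\pi_{n+k}(\Sigma^kX)\to\pi_n^s(X)$ is onto.*

For instance, if $\frac87\,2^r\le n\le\frac89\,2^{r+1}$, the whole $n$-stem is born on spheres of dimension at most $\frac{23}{24}n+3$. Since $d(n)\le n/3$, we always have $s(n)>d(n)/8-3$. So for $2^r\le n\le\frac32\,2^r$, $r\geq 4$, the best saving valid for all $X$ lies between $d(n)/8-3$ and $2d(n)+2$, by Example 2.

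Facts (3) and (4) turn Theorem 1 into a statement on immersions.

**Corollary.** *If $k\ge n-s(n)$, every immersion of a closed $n$-manifold in $\mathbb R^{n+k}$ with trivial normal bundle is regularly homotopic to an embedding.*

Since $s(n+1)\ge s(n)-1$, we may also apply Theorem 1 to both $n$ and $n+1$ and use (2).

**Corollary.** *If $k\ge n-s(n)+2$, there is a short exact sequence*
$$0\to\pi^s_{n+k+1}(D_2\Sigma^kX)\to\pi_{n+k}(\Sigma^kX)\to\pi_n^s(X)\to0 .$$
*In particular, $\pi_{n+k}(S^k)$ is an extension of $\pi_n^s$ by $\pi^s_{n+1}(\mathbb RP^\infty/\mathbb RP^{k-1})$.*

Theorem 1 is a consequence of the following stable statement, proved in §3.

**Theorem 2.** *Let $Y$ be a connective spectrum and let $k\ge n-s(n)$. Then the map $\Sigma^{k-1}D_2\Sigma Y\to D_2\Sigma^kY$, induced by the diagonal of $S^{k-1}$, is zero on $\pi_{n+k}$.*

*Proof of Theorem 1.* By (1), the invariant $\mathcal H$ on $\pi^s_{n+k}(\Sigma^kX)=\pi^s_{n+1}(\Sigma X)$ factors through the homomorphism of Theorem 2 for $Y=\Sigma^\infty X$. Hence it vanishes. Since $k\ge\frac{23}{24}n+2$, fact (2) applies and gives surjectivity. ∎

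Taking for $Y$ the sphere spectrum, we obtain a compression theorem.

**Corollary.** *If $k\ge n-s(n)$, then $\pi_n^s(\mathbb RP^{k-1})\to\pi_n^s(\mathbb RP^\infty)$ is onto.*

*Remark.* For $k=n$, the vanishing of $\mathcal H$ away from powers of $2$ reflects the decomposability of $Sq^{n+1}$, which comes from an odd binomial coefficient. An argument in homology raises the Adams filtration of the obstruction by one only. We use the binomial coefficient as the index of a subgroup of a symmetric group instead. This gives an actual null-homotopy (Lemma 3), which handles all Adams filtrations at once.

The link between symmetric powers and $D_2Y$ is Proposition 1, a filtered form of Lin's theorem [Li], [LDMA]. The closest earlier work is the proof of Lin's theorem by Hahn and Wilson [HW], by descent along $H\mathbb F_2\wedge H\mathbb F_2\to H\mathbb F_2$. The use of topological Hochschild homology for this purpose is their idea. Nikolaus [Ni] has a related proof, which, like ours, tensors $H\mathbb F_2$ with graphs. Filtering a totalization by Postnikov covers is a standard device, see [GIKR]. The steps I believe to be new are the filtered comparison of Proposition 1 and its combination with the transfer in §2.

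## 0. A filtration of the sphere

Here we fix notation and construct the filtration used in the other three sections.

**Definitions.** We work in the $\infty$-category of spectra [Lu], with unit $\mathbb S$, and put $H=H\mathbb F_2$. Homology has coefficients in $\mathbb F_2$. A spectrum *lies in* $[a,b]$ if its homotopy groups vanish outside these degrees.

A *$C_2$-spectrum* is a spectrum $Z$ with an action of $C_2$. Its homotopy orbits, homotopy fixed points and Tate construction form a cofiber sequence $Z_h\to Z^h\to Z^t$. The Tate construction is lax symmetric monoidal and vanishes on induced spectra $C_{2+}\wedge Z$ [NS; §I.3]. Let $\sigma$ be the sign representation. The cofiber sequence $C_{2+}\to S^0\to S^\sigma$ gives $Z^t\simeq(Z\wedge S^\sigma)^t$.

A *filtered spectrum* $M$ is a diagram $\dots\to M^{r+1}\to M^r\to\dots$, $r\in\mathbb Z$. We call $r$ the *weight*, and write
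$$\operatorname{gr}^rM=M^r/M^{r+1},\qquad M/r=M^0/M^r .$$
Filtered spectra are multiplied by Day convolution. The functor $\operatorname{gr}$ is symmetric monoidal and preserves colimits. Apart from the shifts in §2, all our filtered spectra are constant in weights $\le0$.

Let $[p]*[q]$ be the complete bipartite graph on the sets $[p]=\{0,\dots,p\}$ and $[q]$. Tensoring in $E_\infty$-rings gives a bicosimplicial $E_\infty$-ring
$$B^{pq}=([p]*[q])\otimes H .$$
For fixed $p$ this is the Amitsur complex of the multiplication $H^{\wedge(p+1)}\to H$. The fiber of the multiplication is $1$-connective, so for connective $Z$ we have (see [DR])
$$\operatorname{Tot}(Z\wedge B^{p\bullet})\simeq Z\wedge H^{\wedge(p+1)}.\tag{$*$}$$

By Bökstedt's theorem (see [KN]), $\pi_*(S^1\otimes H)$ is a polynomial ring over $\mathbb F_2$ on one generator of degree $2$. A connected graph is homotopy equivalent to a wedge of circles. Hence, naturally in $p$ and $q$,
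$$\pi_*B^{pq}=\operatorname{Sym}(W^{pq}),\qquad W^{pq}=\pi_2B^{pq}=H_1([p]*[q])=\tilde H_0([p])\otimes\tilde H_0([q]).$$

Call a bicosimplicial object *$r$-bounded* if its normalization vanishes when $p>r$ or $q>r$. Its totalization is then a finite limit, which lowers connectivity by at most $r$ in each of the two directions. Totalization of bounded objects commutes with exact functors and, by the Eilenberg–Zilber theorem, with tensor products. The normalization of $W$ is a single $\mathbb F_2$ in bidegree $(1,1)$. Therefore $W^{\otimes r}$ and its quotients $\operatorname{Sym}^rW$ and $\Lambda^rW$ are $r$-bounded.

For a connective spectrum $Z$, define a filtered spectrum $F(Z)$ by
$$F^r(Z)=\operatorname{Tot}\,\tau_{\ge r}(Z\wedge B^{\bullet\bullet}).$$
The functor $F$ is lax symmetric monoidal and depends only on the $2$-localization of $Z$. It comes with a natural map $Z\to F^0(Z)$.

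**Lemma 1.** *Let $Z$ be a finite connective spectrum.*

*(a) $\operatorname{gr}^rF(Z)$ is an $H$-module lying in $[0,r]$.*

*(b) $F$ preserves those cofiber sequences of connective spectra that are short exact in homology.*

*(c) $\operatorname{gr}^0F(\mathbb S)\simeq\operatorname{gr}^2F(\mathbb S)\simeq H$, the pieces of odd weight vanish, and $F(\mathbb S)/4\simeq H\mathbb Z/4$.*

*(d) For $w,e\ge0$, the map $Z\to\tau_{<w-e}\operatorname{Tot}_e(Z\wedge H^{\wedge(\bullet+1)})$ factors naturally through $F(Z)/2w$.*

*Proof.* Each $B^{pq}$ admits an $H$-module structure. A sequence as in (b) therefore gives short exact sequences of the groups $\pi_*(-\wedge B^{pq})$, so $\tau_{\ge r}$ preserves it. This proves (b).

For the same reason, the Atiyah–Hirzebruch spectral sequence for $Z\wedge B^{pq}$ collapses. Thus $\pi_r(Z\wedge B^{\bullet\bullet})$ has a finite filtration with quotients $H_c(Z)\otimes\operatorname{Sym}^bW$, where $c+2b=r$, and so it is $r/2$-bounded. Since
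$$\operatorname{gr}^rF(Z)=\operatorname{Tot}\,\Sigma^rH\pi_r(Z\wedge B^{\bullet\bullet}),$$
we get (a). Passing to the limit over Postnikov towers, we also see that $F^r(Z)$ is connective, and that $\operatorname{Tot}\tau_{\ge 2w}(Z\wedge B^{p\bullet})$ is $w$-connective for each $p$.

The graded pieces in (c) are read off from $\pi_*B^{\bullet\bullet}$. So $F(\mathbb S)/4$ is the Eilenberg–Mac Lane spectrum of a group of order $4$. By $(*)$, $F^0(\mathbb S)$ is the $2$-completed sphere. As $F^4(\mathbb S)$ is connective, the group is a quotient of the $2$-adic integers, and hence is cyclic.

For (d), replace the totalization in $p$ by the partial totalization $\operatorname{Tot}_e$. By $(*)$, this turns $F^0(Z)$ into $\operatorname{Tot}_e(Z\wedge H^{\wedge(\bullet+1)})$. It turns $F^{2w}(Z)$ into a $(w-e)$-connective spectrum, and dividing by the latter does not change $\tau_{<w-e}$. ∎

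## 1. The filtered Segal conjecture

The aim of this section is Proposition 1. Later we need only its statement and the definitions preceding it.

**Definitions.** For a connective $C_2$-spectrum $Z$, define a filtered spectrum $T(Z)$ by $T^r(Z)=F^{2r}(Z)^t$. Then
$$A=F(\mathbb S)\qquad\text{and}\qquad R=T(\mathbb S)$$
are filtered $E_\infty$-rings, and $T(Z)$ is an $R$-module. Put $K=\operatorname{gr}^0R=H^t$, so that $\pi_*K=\mathbb F_2[u^{\pm1}]$ with $|u|=1$.

The Tate diagonal $Y\to(Y\wedge Y)^t$ is a lax symmetric monoidal natural transformation [NS; §§III.1, III.3]. For $Y=S^c$ it is induced by the diagonal $S^c\to S^c\wedge S^c$. The composites
$$F^r(Y)\to\bigl(F^r(Y)\wedge F^r(Y)\bigr)^t\to F^{2r}(Y\wedge Y)^t$$
define a lax symmetric monoidal transformation $\delta_Y\colon F(Y)\to T(Y\wedge Y)$. In particular, $\varphi=\delta_{\mathbb S}\colon A\to R$ is a map of filtered $E_\infty$-rings.

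Let $V$ be the filtered spectrum with $V^1=\mathbb S$ and $V^r=0$ for $r\ne1$. Thus $\operatorname{gr}^1V=S^0$ and $\operatorname{gr}^0V=S^1$. A homotopy class of maps $V\to M$ is the same as an element of $\pi_1\operatorname{gr}^0M$. So $u$ gives a map $V\to R$, and hence a map of filtered $E_\infty$-rings
$$\operatorname{Sym}V=\bigoplus_{m\ge0}\operatorname{Sym}^mV\to R,\qquad\operatorname{Sym}^mV=(V^{\wedge m})_{h\Sigma_m}.$$

We need a smaller algebra mapping to $\operatorname{Sym}V$. Let $L$ be the filtered spectrum equal to $\mathbb S$ in weights $\le1$ and to $0$ in higher weights, with its evident map $L\to V$. Let $E$ be the free $E_2$-algebra on $L$, and let $E\langle M\rangle$ denote the free $E_1$-$E$-algebra on $M$. Define $U$ as the pushout of $E_1$-$E$-algebras
$$E\longleftarrow E\langle L\rangle\longrightarrow E\langle V\rangle ,$$
where the left map extends the inclusion $L\to E$. The $E_2$-map $E\to\operatorname{Sym}V$ and the inclusion of $V$ together give a map $U\to\operatorname{Sym}V$.

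The whole construction can be made with an additional grading, in which $L$ and $V$ have degree $1$. Hence $U=\bigoplus_{m\ge0}U_m$, and $U_m\to R$ factors through $\operatorname{Sym}^mV$.

Since $\operatorname{gr}V=\operatorname{gr}L\oplus S^1$, we have $\operatorname{gr}U=\operatorname{gr}E\wedge\mathbb S[u]$, where $\mathbb S[u]$ is the free $E_1$-algebra on $S^1$ in weight $0$. The piece $\operatorname{gr}^rE$ is $\Sigma^\infty_+$ of the space of unordered $r$-point configurations in $\mathbb C$. That space has the homotopy type of a finite complex of dimension $\le r$. Thus
$$\operatorname{gr}^rU_m=\Sigma^{m-r}\operatorname{gr}^rE\quad\text{has cells only in dimensions } m-r,\dots,m\tag{$**$}$$
for $0\le r\le m$, and $\operatorname{gr}^rU_m=0$ for other $r$.

Multiplying $\delta_Y$ by the map $U\to R$, we obtain a natural map
$$\Theta_Y\colon F(Y)\wedge U\to T(Y\wedge Y).$$

**Proposition 1.** *If $Y$ is a finite connective spectrum, the cofiber of $\operatorname{gr}^r\Theta_Y$ has homotopy only in degrees $<r$.*

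Call a graded $K$-algebra *connected* if it vanishes in negative weights and equals $K$ in weight $0$. For such an algebra write $\operatorname{Bar}C=K\otimes_CK$. We use the following standard form of bar–cobar duality.

**Lemma 2.** *Let $C^\bullet$ be a cosimplicial connected graded $E_\infty$-$K$-algebra with $C^0=K$. Suppose that the $p$ consecutive edges $[1]\to[p]$ induce equivalences $(C^1)^{\otimes_Kp}\simeq C^p$. Then $\operatorname{Bar}\operatorname{Tot}C^\bullet\simeq C^1$.*

*Proof.* Let $P^\bullet=C^{\bullet+1}$ be obtained by adjoining an initial vertex to each simplex. It is a $C^\bullet$-algebra, and $\operatorname{Tot}P^\bullet\simeq C^0=K$. By the hypothesis, $P^\bullet\otimes_{C^\bullet}K$ is constant with value $C^1$.

In weight $r$, the normalizations of $C^\bullet$ and $P^\bullet$ vanish above degree $r$, and the bar construction is a finite colimit. So totalization commutes with this relative tensor product, and
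$$\operatorname{Tot}P^\bullet\otimes_{\operatorname{Tot}C^\bullet}K\simeq\operatorname{Tot}(P^\bullet\otimes_{C^\bullet}K)\simeq C^1.\qquad∎$$

*Proof of Proposition 1.* We treat $Y=\mathbb S$ in Steps 1–3 and the general case in Step 4.

*Step 1: dividing by the image of $\varphi$.* Consider the bicosimplicial graded $E_\infty$-rings
$$\bar B^{pq}=\operatorname{gr}\,\tau_{\ge*}B^{pq},\qquad G^{pq}=\operatorname{gr}\,(\tau_{\ge2*}B^{pq})^t .$$
We have $\pi_*\bar B=\operatorname{Sym}W$, with $W$ in weight $2$, and $\pi_*G=\pi_*K\otimes\operatorname{Sym}W$, with $W$ in weight $1$. Both are bounded in each weight, so $\operatorname{gr}A=\operatorname{Tot}\bar B$ and $\operatorname{gr}R=\operatorname{Tot}G$. By naturality of the Tate diagonal, $\operatorname{gr}\varphi$ is the totalization of the similarly defined map $\bar B\to G$.

This map sends $\mu\in W$ to $u^{-2}\mu^2$. Indeed, represent $\mu$ by $S^2\to\tau_{\ge2}B$. The resulting equivariant map $S^2\wedge S^2\to\Sigma^4H\pi_4B$ is $\mu^2$ times the Thom class. On the diagonal $S^2$, the Thom class restricts to the Euler class $u^{-2}$ of $2\sigma$.

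It follows that $\pi_*G$ is free over $\pi_*\bar B$. Put
$$D^{pq}=G^{pq}\otimes_{\bar B^{pq}}H,\qquad D=\operatorname{Tot}D^{\bullet\bullet},$$
where $\bar B\to H$ is the projection onto weight $0$. Then $D^{pq}$ is a connected graded $E_\infty$-$K$-algebra, and
$$\pi_*D^{pq}=\pi_*K\otimes\Lambda(W^{pq}).$$

*Step 2: the map $K\wedge\operatorname{gr}E\to D$ is an equivalence.* This is the map of $E_2$-$K$-algebras extending $\operatorname{gr}E\to\operatorname{gr}R\to D$.

In weight $1$ we have $D_1=\operatorname{gr}^1R\simeq K$. The generator of $\operatorname{gr}^1E$ goes to the image of $u$ under the connecting map $\pi_1\operatorname{gr}^0R\to\pi_0\operatorname{gr}^1R$. By Lemma 1(c), this connecting map is the Bockstein $\hat H^{-1}(C_2;\mathbb F_2)\to\hat H^0(C_2;\mathbb F_2)$, which is an isomorphism. So our map is an equivalence in weight $1$.

The formula for $\pi_*D^{pq}$ shows that $D^{\bullet\bullet}$ satisfies the hypothesis of Lemma 2 in each variable. By boundedness, so does the cosimplicial algebra $q\mapsto\operatorname{Tot}D^{\bullet q}$. Two applications of the lemma give
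$$\operatorname{Bar}^2D\simeq\operatorname{Bar}\operatorname{Tot}D^{\bullet1}\simeq D^{11}\simeq K\oplus\Sigma^2K,$$
with the second summand in weight $1$. The double bar construction of the free $E_2$-$K$-algebra $K\wedge\operatorname{gr}E$ has the same form [Lu; §5.2.3].

If a map of connected algebras is an equivalence in weights $<r$, then $\operatorname{Bar}$ suspends its cofiber in weight $r$. Both double bar constructions vanish in weights $r\ge2$, so the claim follows by induction on $r$.

*Step 3: the estimate for $Y=\mathbb S$.* Regard $K$ and $D$ as $H$-modules via $\operatorname{gr}^0\varphi$. The map $H\wedge\mathbb S[u]\to K$ induces the inclusion $\mathbb F_2[u]\subset\mathbb F_2[u^{\pm1}]$. Its cofiber is therefore an $H$-module with homotopy in negative degrees. Smash it with $\operatorname{gr}E$ and apply Step 2. Since $\operatorname{gr}^rE$ has dimension $\le r$, the cofiber of
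$$\theta\colon H\wedge\operatorname{gr}U\to D$$
in weight $r$ has homotopy only in degrees $<r$.

Now filter $\operatorname{gr}A\wedge\operatorname{gr}U$ by the weight of the first factor, and filter $\operatorname{gr}R$ by the spectra $\operatorname{Tot}(\bar B_{\ge e}\otimes_{\bar B}G)$. Here $\bar B_{\geq e}$ is the part of $\bar B$ of weight $\geq e$. Both filtrations are finite in each weight, and $\operatorname{gr}\Theta_{\mathbb S}$ respects them. The $e$-th quotient of the target is
$$\operatorname{Tot}(\bar B_e\otimes_HD^{\bullet\bullet})=\operatorname{gr}^eA\otimes_HD,$$
and the map on the $e$-th quotients is $\operatorname{gr}^eA\otimes_H\theta$. By Lemma 1(a), its cofiber in total weight $r$ has homotopy only in degrees $<e+(r-e)=r$.

*Step 4: general $Y$.* For $Y=S^c$ we have $F^r(Y)=\Sigma^cA^{r-c}$ and
$$T^r(Y\wedge Y)=\bigl(S^c\wedge S^c\wedge A^{2r-2c}\bigr)^t\simeq\Sigma^cR^{r-c},$$
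where the equivalence is induced by the diagonal of $S^c$. Since $\delta$ is monoidal, $\Theta_{S^c}$ is $\Theta_{\mathbb S}$ with degrees and weights both raised by $c$. So the assertion holds for spheres.

After $2$-localization, $Y$ has a finite cell structure with zero differential modulo $2$. It is thus built by cofiber sequences $Y'\to Y\to S^c$, $c\geq0$, which are short exact in homology. The equivariant cofiber sequences
$$Y'\wedge Y'\to Y\wedge Y\to Q,\qquad C_{2+}\wedge Y'\wedge S^c\to Q\to S^c\wedge S^c$$
are then short exact in homology too. The functor $F$ is additive, so $T$ vanishes on induced spectra. By Lemma 1(b), both $F(Y)\wedge U$ and $T(Y\wedge Y)$, as functors of $Y$, take $Y'\to Y\to S^c$ to a cofiber sequence. Induction on the number of cells completes the proof. ∎

## 2. Symmetric powers

We now deduce a vanishing theorem for $T(Y\wedge Y)$ from Proposition 1. Powers of $2$ enter the argument here.

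For $m\ge1$, let $v(m)$ be the largest power of $2$ dividing $m$. The *$\ell$-shift* of a filtered spectrum $M$ is the map of filtered spectra $M^{*+\ell}\to M^*$ given by the structure maps.

**Lemma 3.** *If $m\ge1$ and $\ell\ge v(m)$, the $\ell$-shift of $\operatorname{Sym}^mV$ is null-homotopic after $2$-localization.*

*Proof.* It suffices to take $\ell=v(m)$. The filtered spectrum $M=\operatorname{Sym}^\ell V$ has $M^r=0$ for $r>\ell$. It also has $M^r=0$ for $r\le0$, because $V^0=0$. So the source of its $\ell$-shift vanishes in positive weights, and is therefore left Kan extended from the weights $\le0$. The target vanishes in those weights. Hence the $\ell$-shift of $M$ is null, and so is that of $\operatorname{Sym}^{m-\ell}V\wedge M$.

The subgroup $\Sigma_{m-\ell}\times\Sigma_\ell\subset\Sigma_m$ has index $\binom m\ell$, which is odd. Consider the composite of the transfer and the projection,
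$$\operatorname{Sym}^mV\to\operatorname{Sym}^{m-\ell}V\wedge\operatorname{Sym}^\ell V\to\operatorname{Sym}^mV .$$
In each weight it acts on the $E^2$-term of the homotopy orbit spectral sequence as multiplication by the index, so it is a $2$-local equivalence. Thus $\operatorname{Sym}^mV$ is $2$-locally a retract of a filtered spectrum with null $\ell$-shift. ∎

**Proposition 2.** *Let $Y$ be a finite connective spectrum, let $w,\ell\ge1$, and let $i\ge w+\ell$. Suppose that $v(m)\le\ell$ whenever $|m-i|<w$. Then the projection*
$$T(Y\wedge Y)/(w+\ell)\to T(Y\wedge Y)/w$$
*is zero on $\pi_i$.*

*Proof.* By Proposition 1, $\Theta_Y$ induces a surjection
$$\bigoplus_{m\geq0}\pi_i\bigl((F(Y)\wedge U_m)/(w+\ell)\bigr)\to\pi_i\bigl(T(Y\wedge Y)/(w+\ell)\bigr).$$
We show that each summand maps to zero in $\pi_i(T(Y\wedge Y)/w)$.

By Lemma 1(a) and $(**)$, the spectrum $\operatorname{gr}^r(F(Y)\wedge U_m)$ lies in $[m-r,m+r]$. So if $|m-i|\ge w$, then $\pi_i\bigl((F(Y)\wedge U_m)/w\bigr)=0$.

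Suppose that $|m-i|<w$. On the $m$-th summand, $\Theta_Y$ factors through $M=F(Y)\wedge\operatorname{Sym}^mV$. Since $m\geq1$, we have $M^0=0$. Hence the projection $M/(w+\ell)\to M/w$ is the suspension of $M^{w+\ell}\to M^w$. This map is null by Lemma 3, because $F(Y)$ is $2$-local. ∎

## 3. Vanishing of the Hopf invariant

This section proves Theorem 2, using Lemma 1 and Proposition 2. We first check that a linear amount of the filtration $F$ retains all the information in a given range of degrees.

**Lemma 4.** *Let $Z$ be a $C_2$-spectrum whose underlying spectrum is finite and connective. Let $j\ge0$ and $w=3j+5$. Then the map $Z\to\tau_{\le j+1}(Z\wedge S^\sigma)$, induced by $S^0\to S^\sigma$, factors equivariantly through $F(Z)/2w$.*

*Proof.* Let $C$ be the cofiber of the composite $\mathbb S\to C_{2+}\to\mathbb S$ of the equivariant transfer and the projection. The map $\mathbb S\to S^\sigma$ factors through $C$. So it suffices to factor the map $Z\to Z'$, where $Z'=\tau_{\le j+1}(Z\wedge C)$.

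The underlying spectrum of $C$ is the mod $2$ Moore spectrum, whose identity has order $4$. Hence the groups $\pi_0Z',\dots,\pi_{j+1}Z'$ are killed by $4$. It follows that $Z'$ has an equivariant filtration with $2j+4$ layers, each a suspended Eilenberg–Mac Lane spectrum of an $\mathbb F_2[C_2]$-module.

Let $\bar H$ be the fiber of $\mathbb S\to H$. Each layer $J$ is an equivariant retract of $H\wedge J$, so $\bar H\wedge J\to J$ is null. By induction on the layers, $\bar H^{\wedge(2j+4)}\wedge Z'\to Z'$ is equivariantly null. Therefore $Z\to Z'$ factors through
$$Z/(\bar H^{\wedge(2j+4)}\wedge Z)=\operatorname{Tot}_{2j+3}(Z\wedge H^{\wedge(\bullet+1)}),$$
and hence through its $(j+1)$-truncation. Now apply Lemma 1(d) with $e=2j+3$, so that $w-e=j+2$. That factorization is natural, and so it is equivariant. ∎

*Proof of Theorem 2.* Since $D_2$ commutes with filtered colimits, we may assume that $Y$ is finite. Put $Z=Y\wedge Y$. Then $D_2\Sigma^kY=\Sigma^k(Z\wedge S^{k\sigma})_h$, so we must show that
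$$\pi_n\bigl((Z\wedge S^\sigma)_h\bigr)\to\pi_n\bigl((Z\wedge S^{k\sigma})_h\bigr)$$
is zero. This map is induced by a linear inclusion $\sigma\subset k\sigma$. As $k\geq2$, the choice of inclusion is immaterial.

The target vanishes if $k>n$. So let $k=n-j$ with $0\le j\le s(n)$, and put
$$w=3j+5,\qquad\ell=\Bigl\lfloor\frac{n+w}3\Bigr\rfloor .$$
The definition of $s(n)$ gives $w<d(n)$ and $8w<n$.

If $|m-(n+1)|<w$, then $|m-n|<d(n)$, so $m$ is not a power of $2$. Hence $v(m)\le m/3\leq(n+w)/3$, and so $v(m)\le\ell$. Moreover,
$$2(w+\ell)\le\frac{8w+2n}3<n .$$
Thus Proposition 2 applies with $i=n+1$.

For $r\ge1$ put $Z_r=(F(Z)/2r)\wedge S^\sigma$, so that $(Z_r)^t\simeq T(Z)/r$. We have a commutative diagram with exact top row:
$$\begin{array}{ccccc}
\pi_{n+1}\bigl(T(Z)/(w+\ell)\bigr)&\longrightarrow&\pi_n\bigl((Z_{w+\ell})_h\bigr)&\longrightarrow&\pi_n\bigl((Z_{w+\ell})^h\bigr)\\
\downarrow&&\downarrow\\
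\pi_{n+1}\bigl(T(Z)/w\bigr)&\longrightarrow&\pi_n\bigl((Z_w)_h\bigr).
\end{array}$$
By Lemma 1(a), $Z_{w+\ell}$ has homotopy only in degrees $\le2(w+\ell)<n$. So the upper right group vanishes. The left vertical map is zero by Proposition 2, and hence the middle vertical map is zero.

Consequently every $x\in\pi_n((Z\wedge S^\sigma)_h)$ maps to zero in $\pi_n((Z_w)_h)$. By Lemma 4, $x$ maps to zero in the homotopy orbits of $\tau_{\le j+1}(Z\wedge S^\sigma)\wedge S^\sigma$. Including the last factor in $S^{(k-1)\sigma}$, we find that $x$ also maps to zero in the homotopy orbits of
$$\tau_{\le j+1}(Z\wedge S^\sigma)\wedge S^{(k-1)\sigma}=\tau_{\le n}(Z\wedge S^{k\sigma}).$$
Homotopy orbits preserve connectivity, so this truncation does not affect their $n$-th homotopy group. Thus $x$ maps to zero in $\pi_n((Z\wedge S^{k\sigma})_h)$. ∎

*Remark.* The constants $24$ and $3$ come from the crude count in Lemma 4, and I do not claim that they are best possible.

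*Remark.* The regular homotopies given by Theorem 1 need not be small. To approximate a given map by embeddings, as in [Ak] and [Me], the null-bordism has to be found inside the double point set of that map. The proof above does not give this, because Proposition 1 concerns only $C_2$-spectra of the form $Y\wedge Y$. So the following is left open.

**Problem.** *Is there a $c>0$ such that, whenever $d(n)$ is large enough, every map between closed stably parallelizable $n$-manifolds can be approximated by embeddings in $\mathbb R^{2n-\lfloor c\,d(n)\rfloor}$?*

A positive answer would embed every inverse limit of such manifolds in the same Euclidean space.
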